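# Schrödinger operators with few resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger operators with real, smooth, compactly supported potentials in odd dimensions $d\ge3$. We show that for a Baire generic potential the number of resonances in the disk of radius $r$ is at most $r^{d_*+o(1)}$ along a sequence of radii, where $d_*=d-\frac{d-1}{d+17}$. Along another sequence it is at least $cr^d$. Thus the conjectured lower bound $cr^d$ fails by a power of $r$. The proof uses homogenization, pole placement and weighted $\bar\partial$-estimates.

## 1. Introduction and main results

We study the operator $-\Delta+V$ in $L^2(\mathbb R^d)$, where $d$ is odd and $V$ is real, bounded and compactly supported. The resolvent $(-\Delta+V-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\mathbb C_+$ to $\mathbb C$, and its poles are the resonances, see [DZ19]. Let $\mathcal N(r,V)$ be their number in the disk $|\lambda|\le r$, with multiplicity.

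On the line the potential controls this number from both sides. Zworski [Z87] proved that $\mathcal N(r,V)\sim2\gamma r/\pi$, where $\gamma$ is the diameter of the support. Korotyaev [K16] obtained explicit upper bounds in terms of $\gamma$ and norms of $V$. For $d\ge3$ the following is known.

Firstly, $\mathcal N(r,V)\le Cr^d$ [Z89a]. This is attained by suitable radial potentials [Z89b], [St06], and by almost all members of analytic families containing them [DV14].

Secondly, Baire generic bounded potentials satisfy $\limsup\log\mathcal N/\log r=d$ [CH05], and even $\limsup\mathcal N/r^d>0$ [Cu26].

Thirdly, there are bounds for individual potentials. Smooth $V\ne0$ satisfy $\limsup\mathcal N/r>0$ [SB01]. For potentials of one sign, Lax and Phillips [LP69] and Vasy [V97] obtained the bound $cr^{d-1}$. Complex potentials may have no resonances at all [C06].

Zworski [Z17] conjectured that $\mathcal N(r,V)\ge cr^d$ for all large $r$ and every real $V\neq0$. We show that even the exponent is wrong. Let $B$ be the open unit ball, and let $\mathcal X$ be the Fréchet space of real $C^\infty$ functions supported in $\overline B$. Put
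$$d_*=d-\frac{d-1}{d+17}.$$

**Theorem 1.1.** *Let $d\ge3$ be odd. All $V$ in a dense $G_\delta$ subset of $\mathcal X$ satisfy*
$$\liminf_{r\to\infty}\frac{\log \mathcal N(r,V)}{\log r}\le d_*,\qquad \limsup_{r\to\infty}\frac{\mathcal N(r,V)}{r^d}>0 .$$

This follows from a result at one scale. Let $s_V(\kappa)$ be the determinant of the scattering matrix at $\lambda=i\kappa$. Apart from finitely many points, its zeros in $\operatorname{Re}\kappa>0$ correspond to the resonances $-i\kappa$.

**Theorem 1.2.** *Let $V_0\in\mathcal X$ be a polynomial times a radial function which is supported in $B$ and lies in every Gevrey class of order greater than $1$. Let $M\in\mathbb N$. For all large $k$ there are $V,V'\in\mathcal X$, at distance at most $e^{-\sqrt k}$ from $V_0$ in $C^M$, such that:*

*i) $\log|s_V(\kappa)|\le Ck^{d_*}$ for $|\kappa|=k$, $\operatorname{Re}\kappa\ge0$;*

*ii) $s_{V'}$ has at least $c_dk^d$ zeros in the disk $|\kappa-k/2|<k/4$, where $c_d>0$ depends only on $d$.*

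**Remarks.** 1) No lower bound $\mathcal N(r,V)\ge cr^{p}$ with $p>d_*$ holds for all real $V\ne0$ and all large $r$. In $\mathbb R^3$ we have $d_*=2.9$. As $d\to\infty$, the difference between $d_*$ and the Lax–Phillips exponent $d-1$ tends to zero.

2) For generic $V\in\mathcal X$ there is no Weyl law, and $\log\mathcal N/\log r$ has no limit.

3) We do not claim that $d_*$ is optimal. We also do not decide whether $\limsup\mathcal N/r^d>0$ for every real $V\ne0$.

We describe the proof. We add a weak spherical mirror to $V_0$, which makes the resonances nearly explicit. A rapidly oscillating potential then acts as a prescribed differential operator. With it we create a wave that is almost a resonant state for every $\kappa$ in a large domain. This factors $s_V$ into a reference determinant and a small scalar function whose residues we can prescribe. We choose the residues so that the poles cancel almost all zeros of the reference determinant.

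Several ideas come from elsewhere. Pole placement near a system with vanishing determinant is due to Wang [W96] in control theory. The second-order effect of oscillating potentials is classical; for resonances see Drouot [D18]. Prescribing a matrix on a degenerate eigenspace is a device of Colin de Verdière [CdV88]. The category argument follows [CH05].

## 2. Proof

### 2.1. Reduction to the sphere

Constants $c,C>0$ may depend on $d,V_0,M$, and are called absolute if they depend only on $d$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $^t$ is the transpose. A function of $\kappa$ is called real if $f(\bar\kappa)=\overline{f(\kappa)}$. We put
$$\sigma=k^{-2/(d+17)}\ge k^{-0.1},\quad \tau=\sigma k,\quad \eta=e^{-2\tau},\quad b=\sigma^2k,\quad l_*=\sigma^{1/2}k,$$
$$n=[k^{0.69}],\quad m=[k^{0.75}],\quad q=4d,\quad K=C_*k .$$
The large absolute constant $C_*$ is fixed in Section 2.7. Note that $kl_*^{d-1}=k^{d_*}$.

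Let $\mathcal H_l$ be the space of spherical harmonics of degree $l-\frac{d-3}2$. Let $P_l$ be the projection onto it, and $N_l=\dim\mathcal H_l\asymp(1+l)^{d-2}$. An operator is diagonal if it is scalar on each $\mathcal H_l$. Put
$$\varphi_l(z)=\sqrt{\pi z/2}\,I_{l+1/2}(z),\qquad v_l(r)=\varphi_l(\kappa r)/\varphi_l(\kappa).$$
Define $\Phi:L^2(\mathbb S^{d-1})\to L^2(B)$ by $\Phi f=r^{-(d-1)/2}v_l(r)f$ for $f\in\mathcal H_l$.

Let $G(\kappa)$ be the resolvent $(-\Delta+\kappa^2)^{-1}$ restricted to $B$, continued analytically in $\kappa$. Separation of variables gives $G(-\kappa)-G(\kappa)=\Phi\mathcal D\Phi^t$, where $\mathcal D$ is diagonal with entries $\mathcal D_l=2(-1)^l\varphi_l(\kappa)^2/\kappa$. The standard formula for the scattering determinant [DZ19, Ch. 3] becomes
$$s_V=\det(1+\mathcal DX_V),\qquad X_V=\Phi^tV\Phi_V=X_V^t,\qquad \Phi_V=(1+GV)^{-1}\Phi .$$
We put $\mathcal L=\mathcal D^{-1}+X_V$. Recall that $X_{V+W}-X_V=\Phi_V^tW\Phi_{V+W}$ and $\|G\|\le(|\kappa|\operatorname{Re}\kappa)^{-1}$.

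Define
$$F(l,\kappa)=\operatorname{Re}\kappa-\int_0^l\operatorname{Re}\operatorname{arcsinh}(t/\kappa)\,dt .$$
Since $\operatorname{Re}\operatorname{arcsinh}z\ge\operatorname{arcsinh}\operatorname{Re}z$ in the right half-plane, we have $F\le0$ for $l\ge3|\kappa|$. For $l\le10|\kappa|$ we have
$$|\nabla_\kappa F|\le C,\qquad c\,l\,|\kappa|^{-2}\operatorname{Re}\kappa\le-\partial_lF\le C. \tag{2.1}$$
We work in the half-annulus
$$\Omega=\{\tau+b+z:\ \operatorname{Re}z>0,\ l_*/10<|z|<2K\}$$
and in its subsets
$$\Omega_i=\{\operatorname{Re}\kappa>0:\ F(l_*,\kappa)>\tau+(2i+2)b,\ |\kappa|<K-ik\},\qquad 0\le i\le q+1 .$$
Their boundaries are at mutual distances at least $cb$. Put $\kappa_l=\sqrt{\kappa^2+l(l+1)}$, so that $\operatorname{Re}\kappa_l\ge\operatorname{Re}\kappa$ and $|\kappa_l|^2\ge|\kappa|\operatorname{Re}\kappa$.

**Lemma 2.1.** *Let $\kappa\in\Omega$. For $l\le10|\kappa|$,*
$$\frac{\varphi_l'(\kappa)}{\varphi_l(\kappa)}=\frac{\kappa_l}{\kappa}+O(\tau^{-1}),\qquad \log\Big|\frac{\mathcal D_l}{\mathcal D_{l+1}}\Big|=2\operatorname{Re}\operatorname{arcsinh}\frac l\kappa+O(\tau^{-1}),$$
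$$\log|\mathcal D_l|=2F(l,\kappa)+O(\sigma^{-1}).$$
*For $l\ge10|\kappa|$ we have $|\mathcal D_l|\le e^{-l}$. Moreover $\|\Phi\|\le1$. On a fixed smaller ball, $\Phi=O(e^{-c\operatorname{Re}\kappa})$, and $\Phi P_l=O(e^{-cl})$ for $l\ge10|\kappa|$.*

**Proof.** The function $t(z)=\varphi_l'/\varphi_l$ equals $(l+1)/z+\sum_j2z/(z^2+j^2)$, where $j$ runs over the positive zeros of $J_{l+1/2}$. So $\operatorname{Re}t>0$ for $\operatorname{Re}z>0$, and the Schwarz–Pick lemma gives $|t'|\le\operatorname{Re}t/\operatorname{Re}z$. Since $t'+t^2=Q:=1+l(l+1)/z^2$ and $|t+\sqrt Q|\ge\operatorname{Re}t$, we get
$$|t-\sqrt Q|\le1/\operatorname{Re}z. \tag{2.2}$$
Together with $\varphi_{l+1}/\varphi_l=t-(l+1)/z$, this gives the three formulas. The power series gives the bound for large $l$. The remaining bounds follow by integrating (2.2) and taking the real part of
$$\int_0^r\Big(\kappa|v_l|^2+\kappa^{-1}\big(|v_l'|^2+l(l+1)s^{-2}|v_l|^2\big)\Big)ds=t(\kappa r)|v_l(r)|^2 .\qquad\blacksquare$$

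In particular, $|\mathcal D_n^{-1}|\le\eta e^{-b}$ on $\Omega$.

### 2.2. A weak mirror

Our mirror reflects every $\mathcal H_l$ except $\mathcal H_n$.

**Lemma 2.2.** *There are real radial $W_1,W_2\in\mathcal X$ with $\|W_i\|_{C^M}\le\eta^{1/3}$, $\|W_2\|_\infty\le k^2\eta$ and $\operatorname{supp}W_1\subset\{r\ge1-\eta^c\}$, such that on $\Omega$*
$$X_{V_0+W_1}+\Phi^tW_2\Phi=y+E_0 .$$
*Here $y$ is diagonal and bounded, and*
$$y_l=\eta\,\frac{n(n+1)-l(l+1)}{2\kappa_l}\,(1+O(\sigma^6))+O(\eta^{1+c}),\qquad l\le10|\kappa|, \tag{2.3}$$
$$\big\|(|\mathcal D^{-1}|+\eta/k)^{-1}E_0\big\|\le C/|\kappa|,\qquad \|E_0P_n\|\le\eta e^{-b}. \tag{2.4}$$

**Proof.** *The mirror.* Let $\vartheta=1/(10M+30)$ and $\delta=\eta^\vartheta$. Fix a real $p\in C_c^\infty(-1,0)$ with $\int p^2=1/4$ whose moments up to order $2/\vartheta$ vanish. Put
$$P(r)=(\eta/\delta)^{1/2}p((r-1)/\delta),\qquad W_1=P''+P'^2 .$$
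Let $l\le k^2$ and $Q=\kappa^2+l(l+1)/r^2$. Write the regular solution of $v''=(Q+W_1)v$ as $e^Pu$. Then $Y=e^{2P}u'/u$ satisfies $Y'=e^{2P}Q-e^{-2P}Y^2$. Comparison with $Y_0=v_l'/v_l$ gives
$$Y(1)-Y_0(1)=\int\big(2P(Qv_l^2+v_l'^2)+2P^2(Qv_l^2-v_l'^2)\big)dr+O(\eta^{1+c}).$$
The term linear in $P$ is $O(\eta^2)$, because of the vanishing moments. Also $(Qv_l^2-v_l'^2)'=-2l(l+1)r^{-3}v_l^2$. By the Wronskian identity, the $l$-th entry of $X_{W_1}$ is $(Y(1)-Y_0(1))(1+O(\eta^c))$. It therefore equals
$$-\eta\,l(l+1)j_l+O(\eta^{1+c}),\qquad j_l=\int_{1/2}^1r^{-3}v_l^2\,dr .$$
Let $W_2$ be $\eta\,n(n+1)r^{-3}$ times a cutoff which is supported in $[1/2,1]$ and equals $1$ on $[3/4,1-\delta]$. Put $y=X_{W_1}+\Phi^tW_2\Phi$.

For $l\le10|\kappa|$ and $1-r\le\tau^{-1}\log^2k$, estimate (2.2) gives
$$v_l^2=e^{-2\kappa_l(1-r)}\big(1+O(k^{-1}\sigma^{-5/2}\log^4k)\big).$$
The rest of the integral $j_l$ is negligible. So $2\kappa_lj_l=1+O(\sigma^6)$, which proves (2.3).

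*The potential $V_0$.* If $\operatorname{Re}\kappa\ge C_1\tau$ with $C_1$ large, then $\|X_{V_0}\|\le\eta^2$ by Lemma 2.1. Suppose now that $\operatorname{Re}\kappa\le C_1\tau$. We claim that
$$\|\mathcal DX_{V_0}\|\le C/|\kappa|. \tag{2.5}$$
For $\omega\in\mathbb S^{d-1}$, the convolution $G_\omega=e^{-\kappa\omega x}Ge^{\kappa\omega x}$ has norm at most $C/|\kappa|$ in $L^2(B)$. This is the free resolvent bound on the imaginary axis, and it extends to the right half-plane by the Phragmén–Lindelöf principle.

Fix a large $g_0$ and let $|g|\le g_0$. The solution of $f_\omega=gV_0(1-G_\omega f_\omega)$ is then uniformly bounded in the norm $\sum_\alpha\|\partial^\alpha f\|_{L^2}/\alpha!^{\gamma}$, for any fixed $\gamma>1$. Up to unitary diagonal factors and a constant, $A(g)=\mathcal D^{1/2}X_{gV_0}\mathcal D^{1/2}$ has the kernel
$$\kappa^{d-2}\int e^{\kappa(\omega+\omega')x}f_\omega(x)\,dx .$$
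We have $\operatorname{Re}\kappa\le C\sigma^{1/2}|\kappa|$. So for $\gamma$ close to $1$ the integral is $O(\exp(-c|\kappa(\omega+\omega')|^{1/\gamma}))$. Schur's test gives $\|A(g)\|\le C/|\kappa|$.

Multiplication by $V_0$ changes $l$ by at most some $D$. So $P_lA(g)P_{l'}$ vanishes at $g=0$ to order at least $|l-l'|/D$, and
$$\|P_lA(1)P_{l'}\|\le C|\kappa|^{-1}g_0^{-|l-l'|/D}.$$
For $l,l'\le10|\kappa|$ we have $|\mathcal D_l/\mathcal D_{l'}|\le e^{C|l-l'|}$. Larger indices contribute $O(e^{C\tau-c|\kappa|})$. Taking $g_0$ large, we get (2.5).

Finally, on a ball containing $\operatorname{supp}V_0$ we have $\Phi_{W_1}=\Phi\mathsf b$ and $(1+GW_1)^{-1}G=G+\Phi\mathsf a\Phi^t$, with diagonal $\mathsf a,\mathsf b$. Their entries are bounded for $l\le k^2$. Replacing the other entries by $0$ and $1$ costs $O(e^{-ck^2})$. Hence
$$E_0=\mathsf bX_{V_0}(1+\mathsf aX_{V_0})^{-1}\mathsf b+O(e^{-ck^2}).$$
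Since $E_0$ is symmetric, (2.4) follows. $\blacksquare$

### 2.3. Potentials that act as differential operators

Consider the shell $1-3k^{-3}\le r\le1-k^{-3}$. Call $f$ *slow with constant $\Gamma$* if $|\partial^\alpha f|\le\Gamma k^{5|\alpha|}$ in the shell for $|\alpha|\le k$. By interior estimates, a solution of $\Delta u=\kappa^2u$ in $1-4k^{-3}<r<1-k^{-3}/2$ is slow with constant $k^C\|u\|_{L^2}$.

Choose real radial cutoffs $\chi,\tilde\chi$, supported in the shell and slow with constant $k^C$. We require $\chi\ge0$, $\int\chi\,dr=1$, and $\tilde\chi=1$ near $\operatorname{supp}\chi$. Consider operators
$$T=\chi\sum_{|\alpha|\le k^{0.745}}t_\alpha(x)\partial^\alpha,\qquad t_\alpha\text{ slow with constant }e^m, \tag{2.6}$$
and define $B_T=\Phi^tT\Phi+(\Phi^tT\Phi)^t$. Then $\|B_T\|\le C^m$. Put
$$\varepsilon^2=\eta e^{-k^{0.78}},\qquad \theta=\varepsilon^2k^{-2m}.$$

**Lemma 2.3.** *There are smooth potentials $V_T$ supported in $\overline B$, affine in $T$ and real for real $T$, such that $\|V_T-V_0\|_{C^M}\le\eta^{1/4}$ and*
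$$X_{V_T}=y+E_0+\theta\,(B_T+O(k^{-m}))\qquad\text{on }\Omega. \tag{2.7}$$
*Here $y$ has been changed by a diagonal operator of norm $O(\eta e^{-m})$, independent of $T$, and (2.3) still holds.*

**Proof.** Every $(c/m)$-dense finite subset of the sphere carries a quadrature with nonnegative weights which is exact in degree $2m$ [MNW01]. Take a symmetric, $(c'/m)$-separated set with symmetric weights. Copy it to $2m+1$ equally spaced spheres in $1\le|\xi|\le2$. This gives points $\xi$ and weights $w_\xi$ of total mass $1$.

The coefficients of a polynomial of degree less than $m$ are at most $C^m$ times its $L^2$ norm on these spheres. So there are real polynomials $\pi_\alpha$, of parity $(-1)^{|\alpha|}$ and size $C^m$, such that
$$\sum_\xi w_\xi|\xi|^2\pi_\alpha(\xi)\xi^{\alpha'}=\delta_{\alpha\alpha'},\qquad |\alpha|,|\alpha'|<m. \tag{2.8}$$
Let $\Lambda=k^{100}$ and $\zeta=\Lambda\xi/|\xi|^2$. Define
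$$W=\varepsilon\sum_\xi\sqrt{w_\xi}\,(\tilde\chi+k^{-2m}c_\xi)e^{i\zeta x},\qquad c_{-\xi}=-\chi\sum_\alpha\frac{\alpha!}{|\alpha|!}\frac{\Lambda^{2+|\alpha|}}{(2i)^{|\alpha|}}\pi_\alpha(\xi)\,t_\alpha .$$
The derivatives of $c_\xi$ of order $j\le k$ are at most $C^mk^{6j}$. If $T$ is real, so is $W$.

Expand $X_{V_0+W_1+W}-X_{V_0+W_1}$ in powers of $W$. The solutions $\Phi_{V_0+W_1}f$ are slow, so integration by parts shows that the linear term is $O(\eta^2)$. The terms of order three and higher are $O(\eta^{1.4})$.

We have $G(e^{i\zeta x}f)=e^{i\zeta x}G_\zeta f$, where $\|G_\zeta\|\le1$ and, for every $J$,
$$G_\zeta=\sum_{j<J}|\zeta|^{-2j-2}N_\zeta^j+|\zeta|^{-2J}G_\zeta N_\zeta^J,\qquad N_\zeta=2i\zeta\cdot\nabla+\Delta-\kappa^2. \tag{2.9}$$
With $J=[k/2]$ this shows that $GW\Phi$ is $O(\eta^2)$ outside the shell. Also $\Phi_{V_0+W_1}=\Phi+O(\eta^c)$. So the quadratic term is $-\Phi^tWGW\Phi+O(\eta^{1+c})$. Distinct frequencies differ by at least $k^{99}$, so only opposite frequencies contribute, up to $O(\eta^2)$. On $u=\Phi f$ and $u'=\Phi f'$ we obtain the form
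$$-\varepsilon^2\sum_\xi w_\xi\int(\tilde\chi+k^{-2m}c_{-\xi})u'\;G_\zeta\big[(\tilde\chi+k^{-2m}c_\xi)u\big]\,dx .$$

The part quadratic in $c_\xi$ is $O(\theta k^{-m})$. In the other parts use (2.9) with $J=m$, whose remainder is $O(k^{-90m})$. On $\operatorname{supp}\chi$ we have $N_\zeta^j(\tilde\chi u)=(2i\zeta\cdot\nabla)^ju$. By (2.8), the part linear in $c_\xi$ is therefore $\theta B_T$, up to an admissible error.

By exactness of the quadrature, the remaining part is $\varepsilon^2\int\tilde\chi u'\,R(\Delta,\kappa^2)(\tilde\chi u)$ for a real polynomial $R$. It is diagonal, with norm at most $\varepsilon^2k^{Cm}$. We must cancel its $n$-th entry. After integration by parts this entry is $\varepsilon^2\sum_{j\le m}\kappa^{2j}\int b_jv_n^2\,dr$, with real $b_j$ supported in the shell.

Let $U=n(n+1)/r^2$. The equation $(v_n^2)'''=4(\kappa^2+U)(v_n^2)'+2U'v_n^2$ gives the Lenard recursion
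$$4\kappa^2\int_{1/2}^1fv_n^2\,dr=\int_{1/2}^1\Big(f''-4Uf+2U'\int_r^1f\Big)v_n^2\,dr+\text{boundary terms at }r=\tfrac12$$
for $f$ vanishing near $r=1$. Apply it at most $m$ times, and cut the result off smoothly in $[1/2,3/4]$. By Lemma 2.1 the boundary and cutoff errors are $O(k^{Cm}\eta^c)$. We obtain a real radial $W_3$, with $\|W_3\|_{C^M}\le\varepsilon^2k^{Cm}$, such that $\Phi^tW_3\Phi$ cancels the $n$-th entry up to $O(\eta^{1+c})$.

Put $V_T=V_0+W_1+W+W_2+W_3$. Adding $W_2+W_3$ changes $X$ by $\Phi^t(W_2+W_3)\Phi+O(\eta^{1+c})$. Absorb the diagonal terms into $y$. Since $\eta^{1+c}\ll\theta k^{-m}$, this proves (2.7). $\blacksquare$

We now prescribe $B_T$ on $\mathcal H_n$. Let $\mathcal A$ be the diagonal operator with entries $l(l+1)-n(n+1)$. It is a differential operator on the sphere, with kernel $\mathcal H_n$.

Let $\mathcal G:\mathcal H_n\to\bigoplus_{l\le k^2}\mathcal H_l$ be linear, with $P_n\mathcal G$ symmetric. Let $p$ be a polynomial of degree $O(k^{0.74})$. We claim that there is $T$, bilinear in $(p,\mathcal G)$ and real for real data, with
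$$B_TP_n=p(\kappa)\,\mathfrak m\,\mathcal G+O(\eta^{1/2}),\qquad \mathfrak m_l=\frac{(\kappa/k)^n}{2\varphi_n(\kappa)}\int\chi e^{\kappa r}v_l\,dr. \tag{2.10}$$
If $\|\mathcal G\|$ and $\sup_\Omega|p|$ are at most $k^C$, the coefficients of $T$ are slow with constant $e^{o(m)}$. Note that $\mathfrak m_l^{\pm1}=e^{o(m)}$ for $l\le k^2$.

To prove this, let $Y_j$ be a real orthonormal basis of $\mathcal H_n$, regarded as harmonic polynomials of degree $n'=n-\frac{d-3}2$. A suitable constant multiple $\Pi_j$ of the map $f\mapsto Y_j(\partial)(r^{n'}f)|_{r=1}$ satisfies $\Pi_jY_i=\delta_{ij}$. So a map $\mathcal G$ on $\mathcal H_n$ extends to the differential operator $[\mathcal G]=\sum_j(\mathcal GY_j)\Pi_j$ on the sphere. Put
$$\mathcal G_1=\mathcal G-\tfrac12P_n\mathcal G,\qquad \mathcal T=[\mathcal G_1]-\big[\mathcal A^{-1}(1-P_n)[\mathcal G_1]^tP_n\big]^t\mathcal A .$$
Then $\mathcal TP_n=\mathcal G_1$ and $\mathcal T^tP_n=\frac12P_n\mathcal G$. The operator $\mathcal S=k^{-n}(\partial_r+\frac1r)\cdots(\partial_r+\frac nr)$ sends $\varphi_n(\kappa r)$ to $(\kappa/k)^n\sinh\kappa r$. Hence
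$$T=\chi\,\mathcal T\,r^{-(d-1)/2}p(\partial_r)\,\mathcal S\,r^{(d-1)/2}$$
satisfies (2.10). Its order is $O(k^{0.74})$, and the size of its coefficients is at most $k^{Cn}C^{\deg p}$.

### 2.4. An approximate resonant state for every $\kappa$

Choose a real orthonormal system $e_0,\dots,e_n,f_1,\dots,f_n$ in $\mathcal H_n$. Let $\beta$ range over $\bigoplus_{l\le k^2}\mathcal H_l$, with $\|\beta\|$ the maximum of its coefficients in a real orthonormal basis. Let $P_{\le}=\sum_{l\le k^2}P_l$.

**Lemma 2.4.** *For $\|\beta\|\le1$ and $g\in H^\infty(\Omega;L^2(\mathbb S^{d-1}))$ with $\|g\|\le e^{-k}$, there are a potential $V(\beta,g)$ of the form $V_T$ and a function $\phi\in H^\infty(\Omega;\mathcal H_n)$ with the following properties. They depend holomorphically on $(\beta,g)$ and are real for real data. We have $\langle\phi,e_0\rangle=1$ and $\|\phi\|\le k$. Moreover:*

*a) $\|P_\le(\mathcal L\phi-g)\|\le e^{-k^{1.17}}$ on $\Omega_0$.*

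*b) The compression of $\mathcal L$ to $\mathcal H_n\ominus e_0$ has an inverse of norm at most $\theta^{-1}e^m$, and $\|(1-P_n)XP_n\|\le\theta k^{-m/2}$.*

*c) $X=X^0+\theta B_{\chi\mathcal A\beta\mathcal A}+O(\theta k^{-m/2})$, where $X^0$ does not depend on $(\beta,g)$.*

**Proof.** Let $Z$ be the real conformal map of $\Omega$ onto the unit disk with $Z(\tau+b+K)=0$. In the variable $\log z$ the domain is a rectangle of height $\pi$. By reflection, $Z$ extends boundedly to a $cl_*$-neighbourhood of $\Omega$. Comparison with $\operatorname{Re}(z-l_*^2/(100z))$ and Hopf's lemma give $|Z|\le1-cb/k$ on $\Omega_0$.

The Green function of $\mathbb C\setminus\overline\Omega$ with pole at infinity is at least $cl_*/k$ on the boundary of this neighbourhood. By the Bernstein–Walsh theorem, each $Z^j$ with $j\le2n$ is within $e^{-n}$ on $\Omega$ of a real polynomial of degree $O(n\sigma^{-1/2})=O(k^{0.74})$.

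Let $w$ be the approximant of $Z^n$. Let $M_0$ be the identity on the orthogonal complement of our system in $\mathcal H_n$. On the span of the system let
$$M_0=\sum_{j=1}^n\big(f_j\otimes(e_j-we_{j-1})+(e_j-we_{j-1})\otimes f_j\big).$$
This symmetric matrix annihilates $\phi_0=\sum_{j=0}^nw^je_j$. Its compression to $\mathcal H_n\ominus e_0$ has an inverse of norm $O(n)$.

Let $x=x'+x''e_0$ be a polynomial in $Z$ of degree less than $n^2$, where $x'$ takes values in $\operatorname{Ran}(P_\le-P_n)$ and $x''$ is scalar. Write
$$x'=\sum_jx_j'Z^{nj},\quad \deg x_j'<n,\qquad x''=\sum_jx_j''Z^{2nj},\quad \deg x''_j<2n .$$
In $x_j'$ and $x_j''$ replace the powers of $Z$ by their approximants. Define $C_xe_j=x_j'+x_j''e_j$, and let $C_x$ vanish on the rest of $\mathcal H_n$. Then
$$(1-P_n)C_x\phi_0+\langle C_x\phi_0,\phi_0\rangle e_0=x+O(k^Ce^{-n}\|x\|).$$

Let $T$ be the sum of $\chi\mathcal A\beta\mathcal A$ and the operators given by (2.10) for $M_0$ and $C_x$. The first summand does not contribute to $B_TP_n$. By (2.3), (2.4) and (2.7),
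$$\theta^{-1}\mathfrak m^{-1}P_\le\mathcal LP_n=M_0+C_x+O(k^{-0.9m}).$$
For $\|x\|\le2e^{-n/2}$ define $\phi$ by two requirements: $\langle\phi,e_0\rangle=1$, and $\mathcal L\phi-g$ has no component in $\mathcal H_n\ominus e_0$. First-order perturbation theory gives
$$\mathcal F(x):=\theta^{-1}\mathfrak m^{-1}P_\le(\mathcal L\phi-g)=x+O\big(k^C\|x\|^2+k^Ce^{-n}\|x\|+k^{-0.85m}\big).$$

Let $\Pi$ truncate Taylor series in $Z$ to degrees less than $n^2$. Its norm is at most $n^2$. By Cauchy's estimates, $x\mapsto x-\Pi\mathcal F(x)$ is a contraction of the ball $\|x\|\le e^{-n/2}$. Its fixed point satisfies $\|x\|\le k^{-0.8m}$, which gives b) and c). At the fixed point $\mathcal F=O(|Z|^{n^2})$. This gives a), because $n^2b/k\ge ck^{1.18}$. $\blacksquare$

### 2.5. The reference problem

Let $\tilde{\mathcal D}=\mathcal D(1-e_0\otimes e_0)$, and put
$$\mathcal M=1+X\tilde{\mathcal D},\qquad \tilde s=\det\mathcal M,\qquad \mathcal R=\tilde{\mathcal D}\mathcal M^{-1}.$$
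Thus $\mathcal R=\mathcal R^t$ is the inverse of the compression of $\mathcal L$ to $e_0^\perp$, extended by zero, and $\mathcal M^{-1}=1-X\mathcal R$. We call the poles of $\mathcal R$ *nodes*. They are zeros of $\tilde s$. The formula for a rank one perturbation gives
$$s_V=\tilde s\,\mathcal D_n\,\mathcal E,\qquad \mathcal E=\mathcal D_n^{-1}+\langle(X-X\mathcal RX)e_0,e_0\rangle. \tag{2.11}$$
If $\mathcal L\phi=g$ and $\langle\phi,e_0\rangle=1$, then $\mathcal L(\phi-\mathcal Rg)=\mathcal Ee_0$. Pairing with $\phi$, we get
$$\mathcal E=\langle\phi,g\rangle-\langle\mathcal Rg,g\rangle. \tag{2.12}$$

Put $a_l=\mathcal D_ly_l$. Let $\mu_l=|\mathcal D_l^{-1}|+|y_l|$ for $l\ne n$, and $\mu_n=|\mathcal D_n^{-1}|+\eta$. By (2.3), (2.4) and (2.7),
$$\|\mu^{-1}(X-y)\|\le k^{-0.9}. \tag{2.13}$$
Apply Weyl's inequality, using (2.13) for $l\le10|\kappa|$ and $\|X\|\le1$ for larger $l$. On $\Omega$ we obtain
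$$\max(\log|s_V|,\log|\tilde s|)\le\sum_lN_l\log^+|a_l|+Ck^{d-1}. \tag{2.14}$$

Now let $\kappa\in\Omega_0$. Then $|a_l|\ge e^b$ for $l\le l_*$, $l\neq n$, and $|a_l|\le e^{-\tau}$ for $l\ge3|\kappa|$. For $l_*/2\le l\le9|\kappa|$, Lemma 2.1, (2.1) and (2.3) give
$$\log|a_l|=2F-2\tau+O(\sigma^{-1}),\qquad c\sigma^{3/2}\le\log|a_l/a_{l+1}|\le C,$$
$$(\log a_l)'=2\kappa_l/\kappa+O(b^{-1}\log k). \tag{2.15}$$
Let $L(\kappa)\ge[l_*]$ be the largest $l$ with $|a_l|\ge1$.

Call a zero $\kappa_*\in\Omega_0$ of some $1+a_l$ a *centre* of index $l$. Surround it by a disk of radius $r_*=k^{-1/4}$. From (2.15) and $|\kappa_l|^2\ge|\kappa|\operatorname{Re}\kappa$ we obtain four facts.

- The disks are disjoint, and every unit disk contains $O(\sigma^{-3/2})$ centres.
- Each $l$ has at most one real centre, and the other disks do not meet $\mathbb R$.
- Within distance $C(|\kappa|/\operatorname{Re}\kappa)^{1/2}$ of any $\kappa\in\Omega_1$ there is a nonreal centre of index $L(\kappa)$. Here $C$ is absolute.
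- For $l\neq n$ we have $|\mathcal D_l^{-1}+y_l|\ge ck^{-0.3}\mu_l$, except within $r_*/4$ of a centre of index $l$.

By Lemma 2.4 b), eliminating $\mathcal H_n\ominus e_0$ changes the other blocks of $\mathcal L$ by $O(\theta)$. So (2.13) and a Neumann series give
$$\|\mathcal R\|\le e^k\quad\text{on }\Omega_0\text{ at distance at least }r_*/4\text{ from the centres}. \tag{2.16}$$

In a disk of index $l$ we can likewise eliminate all blocks except $\mathcal H_l$. Divide the resulting Schur complement by $r_*(\mathcal D_l^{-1}+y_l)'(\kappa_*)$, and put $z=(\kappa-\kappa_*)/r_*$. We obtain a symmetric $N_l\times N_l$ matrix $S(z)=z+o(1)$, uniformly for $|z|<1$. It factors as
$$S(z)=P(z)(z-A)P(z), \tag{2.17}$$
where $P=1+o(1)$ is symmetric and holomorphic, and $A=o(1)$ is symmetric and constant. This follows from the inverse function theorem in $H^\infty$, since the linearization $(\dot P,\dot A)\mapsto2z\dot P-\dot A$ is an isomorphism with absolute bounds. Thus the disk contains $N_l$ nodes, counted with multiplicity, and they correspond to the eigenvalues of $A$.

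**Lemma 2.5.** *There is a real $\beta$ with $\|\beta\|\le1/2$ such that the following holds for $V(\beta,0)$. All nodes in the disks meeting $\overline{\Omega_1}$ are simple, and their mutual distances exceed $e^{-k^{0.85}}$. Each is the only node inside a small circle on which $\|\mathcal R\|\le e^{Ck}$.*

**Proof.** Let $\varrho=e^{-k^{0.8}}$. For each disk, let $\hat A(\beta)$ be the Taylor polynomial of $A(\beta)$ of order $20$. We claim that for complex $\|\beta\|\le2\varrho$,
$$\|(z-\hat A)v\|\le\varrho\|v\|\quad\Longrightarrow\quad\|v^t\,d\hat A\,v\|\ge\varrho^{1/2}\|v\|^2, \tag{2.18}$$
where $d$ denotes the differential in $\beta$.

Let $\|v\|=1$ and $u=P(z)^{-1}v$. By (2.17), $v^td\hat Av=-u^t\,dS(z)\,u+O(\varrho)$. The derivative of the Schur complement, evaluated on $u$, is $\langle dX\,w,w\rangle$. Here $w$ is the lift of $u$ which solves the eliminated equations. We have $P_lw=u$ and $\|w\|\le C$, and $\|P_{l'}w\|\le Ce^{-l'}$ for $l'\ge10|\kappa|$.

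By Lemma 2.4 c), the derivative in the direction $\dot\beta$ is
$$2\theta\int\chi\dot\beta\,(\mathcal A\Phi w)^2dx+O(\theta k^{-m/2}).$$
The radial integral of $\chi(\mathcal A\Phi w)^2r^{d-1}$ has $L^1$ norm at least $\frac12\|\mathcal Aw\|^2\ge c$. Its harmonics of index above $k^2$ are exponentially small. So some $\dot\beta$ with $\|\dot\beta\|\le1$ makes the derivative at least $c\theta$. The normalizing factor of $S$ is $O(k^C\eta)$, and $\theta/\eta\ge e^{-2k^{0.78}}$. This proves (2.18).

The discriminant of $\hat A$ does not vanish identically. Otherwise, near a generic point there would be a holomorphic multiple eigenvalue $z$ with a holomorphic eigenspace. A multiple eigenvalue of a complex symmetric matrix has an eigenvector with $v^tv=0$. Then $v^td\hat Av=dz\,v^tv=0$, contrary to (2.18).

The product of the discriminants over all disks is a polynomial of degree at most $k^C$ in at most $k^C$ variables. Let $\beta$ maximize its modulus on the real cube $\|\beta\|\le\varrho$. By Markov's inequality, it has no zero in the complex polydisk of radius $\varrho k^{-C}$ about $\beta$. On this polydisk the eigenvalues $z_j$ of $\hat A$ are holomorphic, and so are the eigenvectors, normalized by $v_j^tv_j=1$.

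Since $dz_j=v_j^td\hat Av_j$, Cauchy's estimates and (2.18) give $\|v_j\|\le\varrho^{-1}$ on the half polydisk, and $\|dv_j\|\le\varrho^{-5/2}$ at $\beta$. Let $D=z_i-z_j$. Applying Cauchy's estimate to $\sqrt D$ gives $\|dD\|\le\varrho^{-3/2}|D|^{1/2}$. Also
$$\|v_i^td\hat Av_j\|=|D|\,\|v_i^tdv_j\|\le\varrho^{-7/2}|D|.$$
Suppose that $|D|\le\varrho^{10}$, and let $v=v_i+\sqrt{-1}\,v_j$. Then $\|v\|\ge\varrho$, $\|(z_i-\hat A)v\|\le\varrho^9$ and $\|v^td\hat Av\|\le2\varrho^{7/2}$. This contradicts (2.18).

So the gaps exceed $\varrho^{10}$, and $\|(z-\hat A)^{-1}\|\le\varrho^{-14}$ on the circles $|z-z_j|=\varrho^{11}$. Since $A-\hat A=O(\varrho^{20})$, the lemma follows. $\blacksquare$

### 2.6. Prescribing the residues

Fix $\beta$ from Lemma 2.5. Let $U$ be the union of $\Omega_1$ and the disks meeting $\overline{\Omega_1}$. Let $\kappa_j$ be the nodes of $V(\beta,0)$ in $U$. Put $\rho=e^{-k^{1.1}}$. Let $\mathbf A$ be the set of vectors $\alpha=(\alpha_j)$ with $|\alpha_j|\le\rho$ which take conjugate values at conjugate nodes.

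**Lemma 2.6.** *There is a continuous family of real potentials $V_\alpha=V(\beta,g_\alpha)$, $\alpha\in\mathbf A$, with simple nodes $\kappa_j(\alpha)=\kappa_j+O(\rho^{1/2})$, such that on $U$*
$$\mathcal E=h_\alpha-\sum_j\frac{\ell_j(\alpha)^2}{\gamma_j(\alpha)(\kappa-\kappa_j(\alpha))} .$$
*Here $h_\alpha$ is holomorphic, and*
$$|h_\alpha|\le\rho^{5/2},\qquad e^{-Ck}\le|\gamma_j|\le e^{Ck},\qquad \ell_j=\alpha_j+O(\rho^{3/2}),\qquad \ell_j(0)=0 .$$
*All these objects are continuous in $\alpha$ and respect conjugation.*

**Proof.** Let $\mathcal M_0,\mathcal R_0$ correspond to $V(\beta,0)$. On $\Omega$ we have $\|\mathcal M_0\|\le e^{Ck}$. Choose $\psi_j\in\ker\mathcal M_0(\kappa_j)$, compatibly with conjugation, so that $w_j=\tilde{\mathcal D}\psi_j$ is a unit vector. Define
$$g=\sum_j\alpha_j\frac{\mathcal M_0(\kappa)\psi_j}{\kappa-\kappa_j},\qquad\text{so that}\qquad \mathcal R_0g=\sum_j\frac{\alpha_jw_j}{\kappa-\kappa_j}. \tag{2.19}$$
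Then $g\in H^\infty(\Omega)$ and $\|g\|\le e^{Ck}\rho$. Let $g_0\in H^\infty(\Omega)$ be $\langle\mathcal R_0g,g\rangle$ minus its principal parts.

By Cauchy's estimates, the objects in Lemma 2.4 are Lipschitz in $g$ with constant $e^{Ck}$. So the equation $t=g_0-\langle\phi(\beta,g+te_0),g\rangle$ has a solution $t=O(e^{Ck}\rho)$ in $H^\infty(\Omega)$, by contraction. Then $\hat g=g+te_0$ satisfies $\langle\phi(\beta,\hat g),\hat g\rangle=g_0$.

Next we make Lemma 2.4 a) exact on $U$. The map
$$H^\infty(\Omega)\times H^\infty(U)\to H^\infty(U),\qquad (g',\psi')\mapsto g'+\mathcal M_0\psi'$$
has a real right inverse of norm $e^{Ck}$. Indeed, given $f$, let $f_-$ be the sum of the principal parts of $\mathcal M_0^{-1}f$ in $U$. Take $g'=\mathcal M_0f_-$ and $\psi'=\mathcal M_0^{-1}f-f_-$. The bound follows from (2.16) and the maximum principle.

Let $\mathcal L,\mathcal M,\phi$ correspond to the parameters $(\beta,\hat g+g')$. Write $\mathcal L\phi-\hat g-g'=\epsilon_1+\epsilon_2$, where $\epsilon_1$ is the part with $l\le k^2$. With $\psi=\psi'-\epsilon_2$, the equation $\mathcal L\phi+\mathcal M\psi=\hat g$ becomes
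$$g'+\mathcal M\psi'=-\epsilon_1+X\tilde{\mathcal D}\epsilon_2 .$$
The right side is holomorphic in $g'$ and is $O(e^{-k^{1.17}})$ for $\|g'\|\le e^{-k}/2$. Also $\mathcal M-\mathcal M_0=O(e^{Ck}(\rho+\|g'\|))$. So the contraction principle gives a real solution with $\|g'\|+\|\psi'\|\le e^{-k^{1.16}}$, continuous in $\alpha$. Put $g_\alpha=\hat g+g'$.

Now $\mathcal L(\phi+\tilde{\mathcal D}\psi)=\hat g-\langle\psi',e_0\rangle e_0$. Since $\mathcal Re_0=0$, formula (2.12) gives
$$\mathcal E=g_0-\langle\mathcal Rg,g\rangle+O(e^{-k^{1.15}}),$$
with a holomorphic error.

We have $\mathcal R-\mathcal R_0=O(e^{Ck}\rho)$ on the set in (2.16) and on the circles of Lemma 2.5. Hence the nodes remain simple, and the nodes and residues move by $O(e^{Ck}\rho)$. By the choice of $g_0$, the function $\mathcal E$ minus its principal parts is $O(e^{Ck}\rho^3)$.

The residue $\Pi_j$ of $\mathcal R$ at $\kappa_j(\alpha)$ is symmetric of rank one. Put
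$$\gamma_j=\langle\Pi_j\bar w_j,\bar w_j\rangle,\qquad \ell_j=\langle\Pi_jg(\kappa_j(\alpha)),\bar w_j\rangle .$$
Then $\langle\Pi_jg,g\rangle=\ell_j^2/\gamma_j$ at the node. For the residues of $\mathcal R_0$, formula (2.19) gives $\ell_j=\alpha_j$ and $|\gamma_j|=\|\Pi_j\|\ge e^{-Ck}$. The stated estimates follow. $\blacksquare$

### 2.7. Estimates for meromorphic functions

By (2.1) we can fix $l_\#=C_2l_*$ so that
$$F(l_\#,\kappa)\le\tau-b\quad\text{whenever }\kappa\in\Omega\text{ and }F(l_*,\kappa)\le\tau+(2q+6)b. \tag{2.20}$$
Put $H=\sum_{l\ge l_\#}N_l\log^+|a_l|$.

Choose integers $1=\nu_2\le\dots\le\nu_{q-1}=N_{[l_*/2]}$ with $\nu_{i+1}\le Ck^{1/4}\nu_i$. We *select* nodes, symmetrically under conjugation, from the disks with nonreal centres. If the centre lies in $\Omega_i\setminus\Omega_{i+1}$, where $2\le i<q$, we select $\nu_i$ nodes. If it lies in $\Omega_q$, we select all of them.

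**Lemma 2.7.** *Let $\alpha\in\mathbf A$. There are numbers $r_j$, indexed by the selected nodes and respecting conjugation, such that $|r_j|<\rho^{7/3}$ and*
$$\log\Big|h_\alpha+\sum_j\frac{r_j}{\kappa-\kappa_j(\alpha)}\Big|<-H+k^{d-1}\log k \tag{2.21}$$
*at all points of $\overline{\Omega_{q+1}}\cap\{|\kappa|\le2k\}$ outside the open disks.*

**Proof.** Let $Q$ be the monic polynomial whose zeros are the selected nodes. Let $\varpi\ge0$ be a standard radial mollifier of radius $R=\sigma^{-3}$. Put
$$u=\varpi*\log|Q|,\qquad p=u-\log|Q|\ge0 .$$
The function $p$ vanishes at distance greater than $R$ from the nodes.

Suppose that at most $\nu$ nodes are selected from each disk within $2R$ of $\kappa$. Suppose also that $\kappa$ is at distance at least $e^{-k^{0.9}}$ from the nodes. Then
$$p(\kappa)\le C\nu(R^2\sigma^{-3/2}\log k+k^{0.9})\le\nu k. \tag{2.22}$$
The density of centres found in Section 2.5 gives
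$$\Delta u\ge c\nu_i\sigma\ \text{ in }\Omega_i\ (i<q),\qquad \Delta u\ge cL^{d-2}\frac{\operatorname{Re}\kappa}{|\kappa|}\ \text{ in }\Omega_q, \tag{2.23}$$
at distance greater than $2R$ from the respective boundaries. The last constant is absolute.

*A potential for the nodes.* Define
$$w=\sum_{l\ge l_\#}N_l\log|1+a_l|+\sum_{\kappa_*}\Big(\sum_j\log|\kappa-\kappa_j(\alpha)|-N_l\log|\kappa-\kappa_*|\Big).$$
The outer sum is over the centres in $\Omega_q$ of index $l\ge l_\#$. The inner sum is over the selected nodes in the disk of $\kappa_*$. In $\Omega_q$, the measure $\Delta w/2\pi$ counts exactly the selected nodes of index at least $l_\#$.

We claim that
$$|\varpi*w-\varpi*H|\le\Gamma:=k^{d-1}\log^2k .$$
Indeed, by (2.15) the first sum differs from $H$ by $O(k^{d-2}\sigma^{-3/2})$ on average. The nonreal centres contribute $O(k^{d-2}r_*\sigma^{-3/2}k)$. The real centres contribute $O(k^{d-1}\log k)$. In particular, $w_1=\varpi*w+\Gamma\ge H\ge0$.

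*The weight.* For $1\le i\le q$ choose a cutoff $\chi_i$ which equals $1$ within $cb$ of $\Omega_{i+1}$ and vanishes within $cb$ of the complement of $\Omega_i$. We may assume $|\nabla\chi_i|\le C/b$ and $|\Delta\chi_i|\le C/b^2$. Let $\chi_0$ be a fixed cutoff, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
$$v=C_0k^{d-1}\operatorname{Re}\kappa\;\chi_0(|\kappa|/K)^{2d-2}.$$
The absolute constant $C_0$ is chosen so that $v\ge w_1$ for $|\kappa|\le3k$. Define the compactly supported function
$$\Psi=-k^2\sigma^6\sum_{i=2}^{q-1}\nu_i\chi_i-\min(\chi_qw_1,v)\le0,$$
where the minimum is taken to be zero outside $\Omega_q$. We show that $u+\Psi$ is subharmonic.

Where $\chi_i$ varies and $i<q$, its contribution to $\Delta\Psi$ is $O(\nu_i\sigma^2)$. This is absorbed by (2.23).

Where $\chi_q=1$ locally, $\Delta(u-w_1)\ge0$ by construction.

Where $\chi_q$ varies and $|\kappa|>K/2$, the minimum is zero.

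Where $\chi_q$ varies and $|\kappa|\le K/2$, condition (2.20) shows that $w_1$ is harmonic and $O(\Gamma)$ in a disk of radius $cb$. So $|\Delta(\chi_qw_1)|\le C\Gamma/b^2$. This is $o(l_*^{d-2}\sigma)$, because $k\sigma^{(d+8)/2}=\sigma^{-9/2}$. It is again absorbed by (2.23).

It remains to consider the points of $\operatorname{supp}\chi_q$ where $v\le\chi_qw_1$. If $|\kappa|<K/4$, then $v$ is harmonic. Otherwise we use $w_1\le CL^{d-1}\operatorname{Re}\kappa$, which gives $\chi_0^2\le CL/k$. Hence
$$|\Delta v|\le CK^{-2}k^{d-1}\chi_0^{2d-4}\operatorname{Re}\kappa\le CkK^{-2}L^{d-2}\operatorname{Re}\kappa,$$
with absolute constants. We now fix $C_*=K/k\ge10q$ so large that this is at most half the lower bound in (2.23). Thus $u+\Psi$ is locally a maximum of subharmonic functions.

*The $\bar\partial$-problem.* Hörmander's theorem [H94, Theorem 4.2.6] states the following. For a subharmonic $\varphi$ on $\mathbb C$, the equation $\bar\partial Y=f$ has a solution with
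$$\int|Y|^2e^{-\varphi}(1+|\kappa|^2)^{-1}\le\int|f|^2e^{-\varphi}(1+|\kappa|^2).$$
Take $\varphi=2(u+\Psi)$ and $f=Qh_\alpha\bar\partial\chi_1$. Since $\Psi=0$ on $\operatorname{supp}f$, we get
$$\int|Y/Q|^2e^{-2p-2\Psi}(1+|\kappa|^2)^{-1}\le k^C\rho^5. \tag{2.24}$$
The function $Y/Q-\chi_1h_\alpha$ is meromorphic on $\mathbb C$, with at most simple poles at the selected nodes. By (2.24) it vanishes at infinity. So it equals $\sum_jr_j/(\kappa-\kappa_j(\alpha))$, and the function in (2.21) equals $Y/Q$ near $\Omega_2$.

On the set in (2.21) we have $\Psi\le-H$ and $p\le Ck^{d-1}$. The mean value inequality on disks of radius $r_*/4$ now gives (2.21), since $H$ is Lipschitz with constant $Ck^{d-1}$.

To bound the residues, we show that $p+\Psi\le Ck$ at distance at least $e^{-k^{0.9}}$ from the nodes. Near disks with $\nu_2=1$ selected node, this is (2.22). Near disks with $\nu_{i+1}$ selected nodes we have $\chi_i=1$, and $\nu_ik^2\sigma^6\ge\nu_ik^{1.4}\gg\nu_{i+1}k$. Near $\Omega_q$ we have $\chi_{q-1}=1$, and
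$$\nu_{q-1}k^2\sigma^6\ge ck^d\sigma^{(d+10)/2}\gg k^{d-1}.$$
Integrating over a small annulus about each node and using (2.24), we get $|r_j|\le e^{Ck}\rho^{5/2}<\rho^{7/3}$. Averaging with the conjugate solution gives the required symmetry. $\blacksquare$

### 2.8. Proof of the main theorems

**Proof of Theorem 1.2.** For each $\alpha$, the vectors $(r_j)$ allowed by Lemma 2.7 form a nonempty convex set. A vector allowed at $\alpha$ is also allowed at nearby points. By a partition of unity we choose $r_j(\alpha)$ continuously on $\mathbf A$.

Take one node from each conjugate pair, together with the real nodes. Then $\mathbf A$ is a product of disks and intervals. Consider the map on $\mathbf A$ with components
$$\ell_j^2+\gamma_jr_j\ \text{ at selected nodes},\qquad \ell_j\ \text{ at the other nodes}.$$
Selected nodes are nonreal, and $\ell_j$ is real at real nodes, so source and target have the same real dimension. On the face $|\alpha_j|=\rho$, the $j$-th component is $\alpha_j^2+o(\rho^2)$ or $\alpha_j+o(\rho)$ respectively. Hence the degree of the map is a power of $2$, and the map vanishes at some $\alpha$.

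Let $V=V_\alpha$ for this $\alpha$. Then $\mathcal E$ is the function in (2.21). By (2.11) and (2.14),
$$\log|s_V|\le\sum_{l<l_\#}N_l\log^+|a_l|+Ck^{d-1}\log k\le Ckl_*^{d-1}=Ck^{d_*} \tag{2.25}$$
in $\Omega_{q+1}\cap\{|\kappa|\le2k\}$, outside the disks. In the rest of $\Omega\cap\{|\kappa|\le2k\}$ we have $H=0$ by (2.20), so (2.25) follows directly from (2.14). The maximum principle extends it into the disks.

It remains to treat the two rectangles $0\le\operatorname{Re}\kappa\le\tau+2b$, $k/2\le|\operatorname{Im}\kappa|\le3k/2$. There $s_V$ is holomorphic and satisfies the standard bound $\log|s_V|\le Ck^d$, with $C$ depending only on $d$ and $\|V\|_\infty$, see [DV14]. On the left side $|s_V|=1$, and on the right side (2.25) holds. Seen from $|\kappa|=k$, the short sides have harmonic measure $O(e^{-c/\sigma})$. This proves i).

For ii), let $V'$ be the potential corresponding to $\alpha=0$. Then $\mathcal E$ is holomorphic in $U$, so every node in $U$ is a zero of $s_{V'}$. In the disk $|\kappa-k/2|<k/4$ we have $L\asymp k$, and every point is at bounded distance from a centre. So this disk contains at least $c_dk^d$ distinct nodes.

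Both potentials are within $\eta^{1/4}\le e^{-\sqrt k}$ of $V_0$ in $C^M$. $\blacksquare$

**Proof of Theorem 1.1.** The potentials $V_0$ of Theorem 1.2 are dense in $\mathcal X$. For $j\in\mathbb N$ define two sets.

Let $A_j$ consist of those $V\in\mathcal X$ for which, for some $k\ge j$, the operator $1+GV$ is invertible and $\log|s_V|<k^{d_*}\log k$ on the half circle $|\kappa|=k$, $\operatorname{Re}\kappa\ge0$.

Let $B_j$ consist of those $V\in\mathcal X$ for which, for some $k\ge j$, the function $s_V$ has at least $c_dk^d$ zeros in $|\kappa-k/2|<k/4$, and $1+GV$ is invertible on the closure of this disk.

These sets are open, because $s_V$ depends continuously on $V\in L^\infty$. They are dense by Theorem 1.2. So $\bigcap_j(A_j\cap B_j)$ is a dense $G_\delta$ set. Its elements satisfy $\limsup\mathcal N(r,V)/r^d\ge c_d$.

For each fixed $V$, the Jensen formula for scattering poles (see [St06] and [DV14, Proposition 3.2]) reads
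$$\int_0^r\frac{\mathcal N(t,V)-\mathcal N(0,V)}t\,dt=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\log|s_V(re^{i\omega})|\,d\omega+O(r^{d-1}).$$
Hence $\mathcal N(k/e,V)\le Ck^{d_*}\log k$ along a sequence $k\to\infty$. $\blacksquare$
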